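\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\co{\colon\thinspace}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cG{\mathcal G}
\def\cZ{\mathcal Z}
\def\cV{\mathcal V}
\def\cH{\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Concordance of anisotropic knots]{Dirichlet functions, Kleinian groups, and the concordance classes of anisotropic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gordon proved that a $\qq$--anisotropic knot with residually nilpotent commutator subgroup is minimal under ribbon concordance. We prove a counterpart for arbitrary locally flat concordances. Consider the $\qq$--anisotropic hyperbolic knots whose commutator subgroup is residually torsion-free nilpotent and whose Alexander polynomial has degree twice the genus and no cyclotomic factor. Two such knots are topologically concordant only if they are isotopic.

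The knots need not be fibered. Within this class, mutation and reversal change the concordance class whenever they change the knot, and the knots of order two are exactly the negative amphichiral ones.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Casson and Gordon~\cite{cg1}, the usual way to separate two algebraically concordant knots has been to compute an invariant of some covering space. Twisted Alexander polynomials made this practical. Kirk and Livingston~\cite{kl} used them to separate $8_{17}$ from its reverse, and Herald, Kirk and Livingston~\cite{hkl} used them to separate $24$ mutants of a pretzel knot. Such computations succeed remarkably often, but each one treats only the knots at hand. One would like a theorem saying that, for a broad class of knots, different knots are never concordant.

For ribbon concordance there are theorems of this kind. Gordon~\cite{gor} found algebraic conditions which force a knot to be minimal in the ribbon ordering. He asked whether a minimal knot lies below every knot concordant to it, a question which includes the slice--ribbon problem. A positive answer would imply that two smoothly concordant knots satisfying his conditions are equal. Here we prove that consequence, in the topological category, for a large part of his class.

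\vskip.1in
\noindent{\bf Anisotropic knots.}
The rational homology of the infinite cyclic cover of a knot carries Milnor's nonsingular skew form~\cite{mil}. The knot is {\em $\qq$--anisotropic} if this form vanishes on no nonzero subspace invariant under the covering transformation. This holds, for instance, if the Alexander polynomial $\Delta_K$ is irreducible, or is a product of distinct symmetric irreducible polynomials.

\begin{definition}
Let $\cG$ be the class of oriented knots $K\subset S^3$ such that
\begin{enumerate}
\item $K$ is hyperbolic;
\item $\Delta_K$ has degree $2g(K)$ and does not vanish at any root of unity;
\item $K$ is $\qq$--anisotropic;
\item the commutator subgroup of the knot group is residually torsion-free nilpotent.
\end{enumerate}
\end{definition}

Conditions (3) and (4) are Gordon's, with (4) in a rational form. The degree condition holds for all alternating knots. Condition (4) holds whenever the canonical component of the character variety contains a reducible character. This and other criteria are discussed in Section~\ref{examples}.

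\vskip.1in
\noindent{\bf Results.}

\begin{theorem}\label{main}
If two knots in $\cG$ are topologically concordant, then they are isotopic as oriented knots.
\end{theorem}

The closest earlier rigidity results assume that the concordance is ribbon or homotopy ribbon. Besides~\cite{gor}, these include the theorem of Casson and Gordon on fibered ribbon knots~\cite{cg2}, its applications by Miyazaki~\cite{miy} and Baker~\cite{bak}, and Boninger's work on positive knots~\cite{bon}. In all of them the group of the concordance is a quotient of a knot group. For a general concordance there is no such control.

Our substitute is a hyperbolic $3$--manifold constructed from the concordance. As in the work of Cochran, Orr and Teichner~\cite{cot}, duality over solvable quotients provides a Lagrangian. It lies in the $L^2$--cohomology of the union of two Seifert surfaces. We observe that it is spanned by the differentials of an {\em algebra} of functions. This is all that is needed for the dipole proof of the uniformization of planar surfaces, due to Hilbert, Koebe and Courant~\cite{cou}, and we obtain a Kleinian group inside a quotient of the group of the concordance (Sections~\ref{unif} and~\ref{core}). Anisotropy implies that the Seifert surfaces have least genus in the resulting $3$--manifold (Sections~\ref{cusps} and~\ref{taut}). When the two surfaces are moved apart in the infinite cyclic cover, this manifold contains long pieces of both knot complements. Comparing those pieces gives the isotopy (Sections~\ref{moving} and~\ref{end}).

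We do not treat satellite knots, polynomials with cyclotomic factors, or relations among three or more knots.

\section{Skew fields}\label{fields}

For a countable group $\Gamma$, let $\cN(\Gamma)\subset\cU(\Gamma)$ be the von Neumann algebra and its algebra of affiliated operators; see~\cite{luck}. Let $D(\Gamma)$ be the division closure of $\cc[\Gamma]$ in $\cU(\Gamma)$. We use the following facts about a locally indicable group $\Gamma$.

\begin{itemize}
\item[(F1)] $D(\Gamma)$ is a skew field with involution, and rank over $D(\Gamma)$ is von Neumann rank. The rank of a matrix over $\cc[\Gamma]$ is the limit of its ranks along any chain of normal subgroups with trivial intersection~\cite{jl}.
\item[(F2)] If $\Gamma$ is residually (locally indicable and amenable), the rank over $D(\Gamma)$ of a matrix over $\cc[\Gamma]$ is at least its rank under any homomorphism to a skew field~\cite{jai}. In particular, a rationally acyclic finite pair is $D(\Gamma)$--acyclic.
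\item[(F3)] If $\Gamma/N$ is free abelian, then $D(\Gamma)$ is the Ore field of the crossed product $D(N)*(\Gamma/N)$; see~\cite{jl}. Thus an epimorphism to $\zz$ gives each element a Laurent expansion.
\item[(F4)] There is a well-ordered {\em complexity} on $D(\Gamma)$ with the following property. If $x$ is not a scalar multiple of a group element, then $x=y\gamma$, where $\gamma\in\Gamma$ and $y\in D(A)$ for a finitely generated subgroup $A$. Moreover, for an epimorphism $\psi\co A\to\zz$, each Laurent term $y_i$ of $y$ has $y_i\gamma$ less complex than $x$~\cite{dhs,jl}.
\end{itemize}

By (F3), a homomorphism $\phi\co\Gamma\to\qq$ defines a derivation $\delta_\phi$ of $D(\Gamma)$ with $\delta_\phi\gamma=\phi(\gamma)\gamma$. Its kernel is $D(\ker\phi)$.

\begin{lemma}\label{meet}
If $J\subset\Gamma$, then $D(\Gamma)\cap\cU(J)=D(J)$.
\end{lemma}

\begin{proof}
Induct on the complexity of an element $x$ of the intersection. Monomials are clear, so write $x=y\gamma$ as in (F4). The polar part of $x$ is supported on $J\cap A\gamma$; choose $h$ in this set. Then $x'=xh^{-1}$ lies in $D(A)\cap\cU(J\cap A)$, so we may assume $J\subset A$. By induction, any Laurent term of $x'$ which lies in $\cU(J)$ lies in $D(J)$.

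Let $N=\ker\psi$ and $\psi(J)=d\zz$. The automorphisms $a\mapsto\zeta^{\psi(a)}a$, with $|\zeta|=1$ and $\zeta^d=1$, fix $x'$. So only exponents in $d\zz$ occur in $x'$. If $d=0$ we are done. Otherwise choose $s\in J$ with $\psi(s)=d$. After multiplying by a power of $s$, write
$$x'=pq^{-1}=q_1^{-1}p_1$$
with $p,q,p_1,q_1\in D(N)[s]$ and $q(0),q_1(0)\ne0$.

Clear denominators on the left, so that $p_1,q_1\in\cN(N)[s]$, and write $x'=ab^{-1}$ with $a,b\in\cN(J)$. Multiply $q_1a=p_1b$ on the left by $q_1(0)^*$ and apply the conditional expectation onto $\cN(J)$. This gives $q_2x'=p_2$, with $p_2,q_2\in\cN(N\cap J)[s]$ and $q_2(0)$ invertible in $\cU(N\cap J)$. Since $q_2p=p_2q$, the Laurent series of $x'$ is $q_2^{-1}p_2$. Its coefficients lie in $\cU(N\cap J)$, hence in $D(N\cap J)$. The linear recurrence they satisfy over $D(N)$ can then be chosen over $D(N\cap J)$. Thus $x'\in D(J)$.
\end{proof}

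A right subspace $L\subset D(\Gamma)^n$ is the graph of a matrix over some subset of the coordinates. We say $L$ is {\em defined over $J$} if this matrix has entries in $D(J)$. By Lemma~\ref{meet}, this holds exactly when the Hilbert module $L\,\cU(\Gamma)\cap\ell^2(\Gamma)^n$ is the sum of its parts supported on the cosets of $J$.

\section{The Lagrangian of a concordance}\label{lag}

Fix concordant knots $K_0,K_1\in\cG$. Let $W$ be the exterior of a concordance, $M=\partial W$, and $\bar W\supset\bar M$ the infinite cyclic covers. Let $\pi_i$ be the group of $K_i$ and $\pi_i'$ its commutator subgroup. The two knots share a meridian $t$ and a longitude $\lambda$. Write $\theta$ for conjugation by $t$.

Choose minimal genus Seifert surfaces $\Sigma_i$, with free groups $F_i$ and lifts $\Sigma_i^k=t^k\Sigma_i$. Let $N_i[a,b]$ be the part of the cyclic cover of the knot exterior between $\Sigma_i^a$ and $\Sigma_i^b$, and let $\Pi_i[a,b]$ be its group. The Seifert matrices are nonsingular, so $N_i[a,b]$ is a rational homology product. Join $\Sigma_0^a$ to $\Sigma_1^b$ by an annulus to get a closed surface $\Sigma(a,b)\subset\bar M$. We work with $\Sigma=\Sigma(0,0)$, but everything through Section~\ref{taut} applies equally to $\Sigma(a,b)$.

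The rational homology of $\bar W$ is finite dimensional, and $t-1$ is invertible on $H_2(\bar W;\qq)$. By~\cite{mil}, $(\bar W,\bar M)$ satisfies rational $3$--dimensional duality, with a fundamental class $[\bar W]$ whose boundary is $[\Sigma]$. Set
$$A=H_1(\Sigma;\cc)=H_1(\bar M;\cc),\qquad P=\ker\big(A\to H_1(\bar W;\cc)\big),\qquad V=A/P.$$
Then $P$ is an invariant Lagrangian, defined over $\qq$, for the intersection form $\omega$. By anisotropy it meets each $H_1(\Sigma_i)$ trivially. So the knots have the same genus $g$, and $H_1(\Sigma_i;\cc)\cong V$. Anisotropy also implies that $t$ is semisimple on $A$ and that each eigenvalue $\alpha$ is Galois conjugate to $\alpha^{-1}$.

Let $\Gamma_n$ be the quotient of $\pi_1\bar W$ by the $n$th term of its rational derived series, and $\Gamma$ the quotient by the intersection of all terms. These groups are locally indicable and satisfy the hypothesis of (F2). Write $D=D(\Gamma)$, and let $I_i$ be the image of $\pi_i'$ in $\Gamma$.

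\begin{lemma}\label{long}
The longitude is nontrivial in $\Gamma$. An essential simple closed curve on $\Sigma_i^k$ which is conjugate in $\Gamma$ to a power of $\lambda$ is boundary parallel.
\end{lemma}

\begin{proof}
The second lower central quotient of $\Gamma$ is rationally $\Lambda^2H_1(\bar W)$ modulo the image of $H_2(\bar W)$, and $1$ is not an eigenvalue on that image. Suppose a curve is conjugate to $\lambda^n$. It is null-homologous, so it bounds a subsurface of some genus $h$. The bivector of this subsurface minus $n$ times that of $\Sigma_i$ has zero invariant part. Contracting with $\omega$ gives $h=ng$. Both assertions follow.
\end{proof}

Let $L\subset D^{4g}$ be the space of cocycles $\pi_1\Sigma\to D$ which come from cocycles on $\Gamma$, evaluated on bases of $F_0$ and $F_1$. Let $\bar L$ be its image in $H^1(\Sigma;D)$. For a $2$--cycle $z$ and classes $a,b$, put $\omega_z(a,b)=\langle a^*\cup b,z\rangle\in D$. The form $\omega_\Sigma$ is nonsingular. Since $\lambda\ne1$, there is an orthogonal splitting
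$$H^1(\Sigma;D)=\cV_0\oplus\cV_1,\qquad \cV_i=H^1(F_i;D),\qquad \dim\cV_i=2g-1.$$
By (F2), cocycles on $F_i$ extend uniquely to $\pi_i'$. Hence $t$ acts semilinearly on $\cV_i$, preserving $\bar L$. In coordinates,
\begin{equation}\label{gauge}
\theta(L)=QL\quad\text{for some }Q\in GL_{4g}\big(D(\langle I_0,I_1\rangle)\big).
\end{equation}

\begin{prop}\label{lagr}
$\bar L$ is a Lagrangian.
\end{prop}

\begin{proof}
It is isotropic because $[\Sigma]=0$ in $H_2(\Gamma;\qq)$. Let $D_n=D(\Gamma_n)$, $n\ge1$. By (F2), the homology of $W$ over the principal ideal domain $D_n[t^{\pm1}]$ is torsion. Duality gives
$$\dim H_j(\bar W,\bar M;D_n)=\dim H_{3-j}(\bar W;D_n).$$
The sequence of the pair then shows that the image of $H^1(\bar W;D_n)$ in $H^1(\bar M;D_n)=H^1(\Sigma;D_n)$ has half the dimension. Every cocycle $\pi_1\bar W\to D_n$ factors through $\Gamma_{n+1}$.

By (F1), $D$ embeds in an ultraproduct $D^*$ of the $D_n$. Call an ultraproduct of cocycles $\Gamma\to D_n$ a {\em limit cocycle}. The limit cocycles restrict to a half-dimensional subspace of $H^1(\Sigma;D^*)$, which is contained in $\bar L\otimes D^*$.
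\end{proof}

The proof shows that each element of $L$ is the restriction of a limit cocycle.

Let $\Phi=H^1(\bar W,\bar M;\qq)$. This is the space of homomorphisms $\Gamma\to\qq$ vanishing on $I_0$ and $I_1$. By duality, $t-1$ is invertible on it.

\begin{lemma}\label{closed}
Given $z\in H_2(\Gamma;\qq)$, there is $\tilde z\in H_2(\bar W;\qq)$ with the same image as $z$ in every $H_2(\Gamma_n;\qq)$. If $\phi\in\Phi$ is dual to $\tilde z$, then for limit cocycles $a,b$,
\begin{equation}\label{stokes}
\omega_z(a,b)=\pm\omega_\Sigma(\delta_\phi a,b).
\end{equation}
\end{lemma}

\begin{proof}
By the five-term exact sequence, the image of $H_2(\Gamma_{n+1};\qq)$ in $H_2(\Gamma_n;\qq)$ lies in the image of $H_2(\bar W;\qq)$. The classes which work for a given $n$ therefore form a decreasing sequence of nonempty affine subspaces of a finite dimensional space. Take $\tilde z$ in their intersection.

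For $D_n$--valued cocycles, $\omega_z(a,b)=\pm\langle\phi\cup a^*\cup b,[\bar W]\rangle$. Differentiating the cocycle identity shows that the cochain $\delta_\phi a$ has coboundary $-\phi\cup a$. Stokes' formula gives (\ref{stokes}), which passes to the ultraproduct.
\end{proof}

\section{Uniformization}\label{unif}

Give $\Sigma$ any conformal structure.

\begin{theorem}\label{koebe}
Among the subgroups of $\Gamma$ which contain the image of $\pi_1\Sigma$ and over which $L$ is defined, there is a smallest one, $H$. It is finitely generated. It has a discrete faithful representation in $PSL_2(\cc)$ whose domain of discontinuity has full measure and is equivariantly isomorphic to the $H$--cover $\Omega$ of $\Sigma$.
\end{theorem}

\begin{proof}
{\em The function space.} Let $\tilde\Sigma$ be the $\Gamma$--cover of $\Sigma$, usually disconnected. Let $\cE$ be the space of closed $L^2$ one-forms on $\tilde\Sigma$ whose classes lie in $\bar L\otimes\cU(\Gamma)$. It is closed under complex conjugation. By Proposition~\ref{lagr}, $\int\alpha\wedge\beta=0$ on $\cE$, and the space of all $L^2$ one-forms is $\cE\oplus*\cE$. Therefore
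\begin{equation}\label{dbar}
\alpha\mapsto\sqrt2\,\alpha^{0,1}\ \text{ is an isometry from $\cE$ onto the $L^2$ forms of type $(0,1)$.}
\end{equation}

Choose a finitely generated $\Gamma^+\subset\Gamma$, containing the image of $\pi_1\Sigma$, in which $\Sigma$ is rationally null-homologous. Its cocycles restrict to an isotropic subspace containing $L$, hence to exactly $L$. After inverting the variable, its $\ell^2(\Gamma)$--valued cocycles are the coboundaries of the {\em Dirichlet functions}: those $f\co\Gamma\to\cc$ with
$$\sum_\gamma|f(\gamma b)-f(\gamma)|^2<\infty\quad\text{for each }b\in\Gamma^+.$$
An equivariant partition of unity converts $f$ to a function $\hat f$ on $\tilde\Sigma$.

Let $\cS_0$ consist of the bounded functions $h$ on $\tilde\Sigma$ such that $dh\in L^2$ and $h-\hat f\in L^2$ for some bounded Dirichlet function $f$. Truncation shows that $d\cS_0$ is dense in $\cE$. A smooth function of finitely many bounded Dirichlet functions is again one, so the same is true of $\cS_0$.

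Fix a small disc in each component $C$ of $\tilde\Sigma$, and let $m_C(h)$ be the mean of $h$ on it. Call components $C,C'$ equivalent if, for some constant $c$,
\begin{equation}\label{resist}
|m_C(h)-m_{C'}(h)|\le c\|dh\|\quad\text{for all }h\in\cS_0.
\end{equation}
Let $\Omega$ be the union of the components equivalent to the base component, and let $H$ be its stabilizer. Then $\Omega/H=\Sigma$.

An inequivalent component can be separated from the base component by functions in $\cS_0$ with values in $[0,1]$ and arbitrarily small energy. Taking products, we find $\chi_n\in\cS_0$ with $0\le\chi_n\le1$, $\|d\chi_n\|\to0$, and $\chi_n\to1_\Omega$ locally in $L^2$. Then $d(\chi_nh)\to1_\Omega\,dh$ for $h\in\cS_0$. So $\cE$ is the sum of its parts on the translates of $\Omega$, and $L$ is defined over $H$.

Let $\cS$ be the closure of $\cS_0|_\Omega$ under local $L^2$ convergence together with $L^2$ convergence of differentials. Then $d\cS$ is the part of $\cE$ on $\Omega$, and (\ref{resist}) holds in $\cS$. Also $\cS$ is preserved by composition with smooth functions having bounded derivatives.

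{\em The dipole.} Choose $p$ in the base component. Let $\sigma$ be supported near $p$, smooth away from $p$, and meromorphic with a simple pole at $p$. By (\ref{dbar}) there is a unique $\alpha\in\cE$ with $\alpha^{0,1}=-\bar\partial\sigma$ away from $p$. It is supported on $\Omega$, so $\alpha=dh$ with $h\in\cS$. The {\em dipole} $\Psi=\sigma+h$ is meromorphic on $\Omega$, with a single simple pole.

If $u,v$ are smooth on $S^2$, then $u\circ\Psi$ and $v\circ\Psi$ lie in $\cS$. Let $n(w)$ count the preimages of $w$ in the components where $\Psi$ is nonconstant. This function is integrable, and isotropy gives
$$0=\int_\Omega d(u\circ\Psi)\wedge d(v\circ\Psi)=\int_{S^2}n\,du\wedge dv.$$
So $n$ is constant almost everywhere. Outside a neighborhood of $p$ the image of $\Psi$ has finite Euclidean area, so $n=1$.

Suppose $\Psi$ had a constant value $w$ on some component. A point has zero capacity, so there are bump functions $u$ with $u(w)=1$ and arbitrarily small support and energy. The functions $u\circ\Psi$ would violate (\ref{resist}). Thus $\Psi$ is open, and $n=1$ shows that it embeds $\Omega$ as a set of full measure. We identify $\Omega$ with its image.

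For $h\in\cS$, isotropy says that $dh$ is closed as a current on $S^2$. Together with (\ref{resist}), this gives
\begin{equation}\label{sob}
\cS=W^{1,2}(S^2).
\end{equation}

{\em The group.} Let $1\ne\gamma\in H$ and $q=\gamma^{-1}p$. For a suitable $c$, the function $\Psi\circ\gamma-c/(\Psi-\Psi(q))$ is holomorphic and lies in $\cS$. By (\ref{dbar}) and (\ref{resist}) it is constant. So $H$ acts by M\"obius transformations. The action on $\Omega$ is free, proper and cocompact, and $\Omega$ is dense. Hence $H$ is discrete, with domain of discontinuity $\Omega$.

Finally, suppose $L$ is defined over a subgroup $J$ containing the image of $\pi_1\Sigma$. Then $\alpha$ is supported on the $J$--orbit of the base component, and so $H\subset J$. Since $L$ is defined over some finitely generated subgroup of $H$, the group $H$ is finitely generated.
\end{proof}

\section{The compact core}\label{core}

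Let $Y$ be a compact core of $({\bf H}^3\cup\Omega)/H$ containing $\Sigma$. We refer to~\cite{mar} for the standard theorems on Kleinian groups used below.

We need a theorem of Herrmann~\cite{her}. Let $(Z,R_+,R_-,\gamma)$ be a connected, irreducible, balanced sutured manifold with infinite fundamental group and with $R_\pm$ and $\gamma$ incompressible. Then it is taut if and only if $(Z,R_-)$ is $L^2$--acyclic.

\begin{lemma}\label{onto}
Write $\partial Y$ as the union of its tori and of nonempty surfaces $R_0,R_1$, which are either disjoint or meet along $\lambda$. Among the surfaces $S$ splitting $Y$ into $Y_0\supset R_0$ and $Y_1\supset R_1$, choose one of least Thurston complexity, and then with fewest components. Then $H^1(Y_i;D)\to H^1(S;D)$ is onto for $i=0,1$. Consequently $H^1(Y;D)\to H^1(S;D)$ is onto.
\end{lemma}

\begin{proof}
The surface $S$ is incompressible. Compress $R_i$ maximally in $Y_i$, and double the resulting manifold along the compressed surface. The double is irreducible, and the two copies of $S$ give it a balanced sutured structure. It is taut, by the cut-and-paste argument of~\cite[Lemma 3.7]{gab}: a competitor in the double folds to a surface in $Y_i$, of no greater complexity, separating $S$ from $R_i$.

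By Herrmann's theorem $H_1(S;D)$ injects into the homology of the double, and so into that of its half. Restoring the $1$--handles preserves injectivity. The last assertion follows from the Mayer--Vietoris sequence.
\end{proof}

\begin{theorem}\label{finite}
The boundary of $Y$ consists of $\Sigma$ and cusp tori.
\end{theorem}

\begin{proof}
Let $\cZ$ be the Hilbert $\cN(H)$--module of $\ell^2$--cocycles $df$ on $H$ for which $\hat f\in\cS$. By (\ref{resist}), restriction to $\pi_1\Sigma$ embeds $\cZ$ in $L\,\cU(\Gamma)$. The cocycles of $\Gamma^+\supset H$ restrict into $\cZ\otimes\cU(\Gamma)$, and they restrict onto $L$. So $\cZ\otimes\cU(\Gamma)$ is spanned by $D$--valued cocycles, and by Lemma~\ref{meet} it is defined over $H$.

A matrix over $D(H)$ has the form $uE^{-1}v$, with $u,E,v$ matrices over $\cc[H]$. Hence, for any finite generating set of $H$, the module $\cZ$ is the closure of a coordinate projection of $\ker E'$, for some matrix $E'$ over $\cc[H]$. Also, the functions $\hat f$ with $df\in\cZ$, together with $C_c^\infty(\Omega)$, span a dense subspace of $W^{1,2}(S^2)$.

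We exploit this by a finite-rank commutator argument like that of Linnell~\cite{lin}. Let $R\subset Y$ be a connected, oriented, properly embedded surface, and let $J\subset H$ be the image of its group. A lift of $R$ separates the universal cover. This gives $J$--invariant partitions $H=H_-\sqcup H_+$ and $\Omega=\Omega_-\cup\Omega_+$. Choose the generating set so that $H_\pm$ are connected in the Cayley graph.

The commutator of $E'$ with the projection onto $\ell^2(H_+)$ has finite rank over $\cN(J)$. So the cocycles in $\cZ$ supported on one side or the other span a subspace of finite $\cN(J)$--codimension. For such a cocycle, $\hat f$ is constant on $\Omega_+$ or on $\Omega_-$, outside a $J$--cocompact neighborhood of the curves dividing them. Let $\cS'\subset W^{1,2}(S^2)$ be the closed span of these functions and of $C_c^\infty(\Omega)$. Then $d\cS'$ has finite $\cN(J)$--codimension in $d\cS$.

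Let $\Omega(J)$ be the domain of discontinuity of $J$. Let $X$ be the set of points of $\Omega(J)\setminus\Omega$ at which $\Omega_+$ and $\Omega_-$ both have positive upper density. With respect to one-dimensional Hausdorff measure, almost every point is a Lebesgue point of a given $W^{1,2}$ function. Moreover, a convergent sequence in $W^{1,2}$ has a subsequence whose Lebesgue values converge almost everywhere for this measure~\cite{eg}. So every member of $\cS'$ is constant almost everywhere on $X$.

Suppose $X$ has positive length. Choose a disc in $\Omega(J)$, disjoint from its $J$--translates, which meets $X$ in positive length. For any $n$ there are smooth $u_1,\dots,u_n$, supported in this disc, such that $1,u_1,\dots,u_n$ are independent on that part of $X$ modulo null sets. The translates of the $du_j$ span a copy of $\ell^2(J)^n$ meeting $d\cS'$ trivially. This contradicts finite codimension.

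Thus $X$ has zero length. By Federer's criterion for finite perimeter~\cite{eg}, $\Omega_+$ agrees almost everywhere with a union of components of $\Omega(J)$ cut along the dividing curves. So the oriented curves $R\cap\Sigma$ bound a subsurface of $\Omega(J)/J$. By Ahlfors' finiteness theorem, they are homologous in $H$ to a sum of parabolic elements.

It follows that the cup product on $\Sigma$ vanishes on those classes in $H^1(H;\qq)$ which kill all parabolics. The same argument applies to every subgroup of finite index. There are finitely many cusps, so along a residual chain of finite regular covers the number of cusps is $o(\text{degree})$. By (F1), the image of $H^1(Y;D)$ in $H^1(\Sigma;D)$ has at most half the dimension. It contains $\bar L$, so it equals $\bar L$, and $\omega_\Sigma$ vanishes on $H^1(Y;D)$.

If $\partial Y$ had other components of genus at least two, apply Lemma~\ref{onto} with $R_0=\Sigma$. Incompressible tori in $Y$ are parallel to cusps, so $\chi(S)<0$. Then $\omega_\Sigma=\pm\omega_S$ would be nonzero on $H^1(Y;D)$, a contradiction.
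\end{proof}

\begin{lemma}\label{unique}
Let $Y'$ be compact, orientable, irreducible and atoroidal, with boundary the union of $\Sigma$ and tori. Suppose $\pi_1\Sigma\to\Gamma$ extends to an injection of $\pi_1Y'$. Then the image is $H$, and $Y'\cong Y$ relative to $\Sigma$, compatibly with the maps to $\Gamma$.
\end{lemma}

\begin{proof}
By the theorems of Thurston and Ahlfors--Bers, $Y'$ has a geometrically finite structure with conformal boundary $\Sigma$. A smooth function on $S^2$ restricts to a Dirichlet function on any orbit in the domain of discontinuity. The cocycles of $\pi_1Y'$ restrict to an isotropic subspace containing $L$, hence to $L$. So the differential of a smooth function lies in $\cE$, and the coordinate on $S^2$ is the dipole.
\end{proof}

\section{The homology of the cusps}\label{cusps}

Tori are invisible to $L^2$--cohomology, so a cusp of $Y$ could a priori absorb some of the genus of $\Sigma_0$. In this section we rule that out.

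Let $\Lambda=\langle I_0,I_1,H\rangle$. By (\ref{gauge}) and the minimality of $H$, we have $\theta(\Lambda)=\Lambda$. Let $C$ be the group of homomorphisms $\Lambda\to\zz$ vanishing on $I_0$ and $I_1$. It is free abelian of finite rank.

\begin{lemma}\label{roots}
The eigenvalues of $t$ on $C$ are roots of unity.
\end{lemma}

\begin{proof}
By (F3), a nonzero $\phi\in C\otimes\rr$ defines a valuation $v$ on $D(\Lambda)$, with $v(\gamma)=\phi(\gamma)$ and residue field $D(\ker\phi)$. Regard $L$ as a subspace of $D(\Lambda)^{4g}$. Let $m(\phi)$ be the supremum of the numbers $m$ such that $L$ has a basis $x_j+y_j$, with the $x_j\in D(\ker\phi)^{4g}$ independent and $v(y_j)\ge m$. Gaussian elimination shows $m(\phi)>0$. The matrix $Q$ in (\ref{gauge}) has entries in $D(\ker\phi)$, so $m(t\phi)=m(\phi)$.

Given such a basis with $m>0$, choose coordinates over which the span of the $x_j$ is the graph of a matrix $x$. Over the same coordinates $L$ is the graph of a matrix $q$, and $v(q-x)\ge m$. Since $H\not\subset\ker\phi$, some entry $ab^{-1}$ of $q$ is not in $D(\ker\phi)$. Here $a,b$ are taken from a finite list of elements of the crossed product, independent of $\phi$. If $x_0$ is the corresponding entry of $x$, then
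$$m\le v(a-x_0b)-v(b)\le c\|\phi\|,$$
with $c$ depending only on the supports of $a$ and $b$. Hence no nonzero orbit of $t$ in $C\otimes\rr$ accumulates at $0$. All eigenvalues therefore have modulus one, and Kronecker's theorem applies.
\end{proof}

No eigenvalue on $A$ is a root of unity, so there is an invariant splitting
$$H_1(\Lambda;\cc)=B\oplus B',\qquad B=A/P_0,$$
where $P_0\subset P$ and the eigenvalues on $B'$ are roots of unity. For $z\in H_2(\Lambda;\cc)$ and $\psi\in H^1(\bar W;\cc)$, write $z(\psi)\in H_1(\Lambda;\cc)$ for the cap product.

\begin{lemma}\label{massey}
Let $z,z'\in H_2(\Lambda;\cc)$ have lifts $\tilde z,\tilde z'$, as in Lemma~\ref{closed}, whose duals $\phi,\phi'$ vanish on $\Lambda$. Suppose $z(\psi)$ and $z'(\psi)$ lie in $B$, and let $x,x'\in A$ represent them. Then $x,x'\in P_0^\perp$ and $\omega(x,x')=0$.
\end{lemma}

\begin{proof}
Use piecewise linear forms on a simplicial model of $(\bar W,\bar M)$, with $\phi,\phi'$ vanishing on $\bar M$. The class $\psi\phi$ is dual to the image of $z(\psi)$ in $H_1(\bar W,\bar M)$, which is zero. So $\psi\phi=da$. For every closed one-form $\xi$,
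$$\int_\Sigma a\xi=\int_{[\bar W]}\psi\phi\xi=\pm\xi(x).$$
The image of $H^1(\bar W)$ in $H^1(\Sigma)$ is Lagrangian. After adding a closed form to $a$, we may therefore assume $a|_\Sigma=\pm\omega(x,\cdot)$. Choose $a'$ similarly.

The triple $(\psi,\phi,a)$ is a flat connection for the Heisenberg group, and its holonomy factors through $\Gamma_2$. Since $\phi$ vanishes on $\Lambda$, the central coordinate restricts to a homomorphism on $\Lambda$, which we also call $a$. It kills $P_0$, so $x\in P_0^\perp$.

The closed form $\psi a$ is pulled back from the Heisenberg group. Thus its integral over $\tilde z'$ can be computed on $z'$, where it equals $\pm a(z'(\psi))=\pm\omega(x,x')$. The same holds with the roles exchanged. Stokes' formula for $aa'$ reads
$$\int_\Sigma aa'=\pm\int_{\tilde z}\psi a'\pm\int_{\tilde z'}\psi a.$$
Each of these three integrals is $\pm\omega(x,x')$, so that number is zero.
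\end{proof}

\begin{prop}\label{rankone}
Under the projection $H_1(\Lambda;\cc)\to B\to V$, the homology of each cusp of $Y$ has image of dimension at most one.
\end{prop}

\begin{proof}
Use a bar for images in $H_1(\bar W;\cc)$, and a subscript for components in generalized eigenspaces of $t$. For a cusp $T$ with basis $a,b$, set
$$T(\alpha,\gamma)=\bar a_\alpha\otimes\bar b_\gamma-\bar b_\alpha\otimes\bar a_\gamma.$$
By Lemma~\ref{closed}, $\bar a\wedge\bar b$ comes from $H_2(\bar W)$, where $1$ is not an eigenvalue. Hence
\begin{equation}\label{one}
T(\alpha,\alpha^{-1})=0.
\end{equation}
Let $u$ embed the group generated by all the eigenvalues, modulo torsion, as a lattice in a Euclidean space. We claim that
\begin{equation}\label{two}
T(\alpha,\gamma)=0\quad\text{whenever }u(\alpha\gamma)\ne0.
\end{equation}

If not, choose a counterexample $(T,\alpha,\gamma)$ with $|u(\alpha)|$ maximal. By symmetry $|u(\gamma)|\le|u(\alpha)|$. Since $u(\gamma)\ne-u(\alpha)$, we get $|u(\alpha^2\gamma)|>|u(\alpha)|>0$.

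Choose a functional $\psi_1$ on $H_1(\bar W;\cc)$, supported on the $\gamma$--space, so that $w=\psi_1(a)b_\alpha-\psi_1(b)a_\alpha$ has $\bar w\ne0$. Let $\psi_2$ be any functional supported on the $\alpha^{-1}$--space, and $T'$ any cusp, with basis $a',b'$. Apply polynomials in $t$ to $[T]$ and $[T']$ to obtain classes $z,z'\in H_2(\Lambda;\cc)$. Choose the polynomials to act as the projections for the eigenvalues $\alpha\gamma$ and $\alpha^{-2}$ respectively, both on $\Lambda^2H_1(\Lambda)$ and on $H_2(\bar W)$. These eigenvalues are not roots of unity, so by Lemma~\ref{roots} the duals $\phi,\phi'$ vanish on $\Lambda$.

The four vectors
$$z(\psi_1)=\pm w,\qquad z(\psi_2),\qquad z'(\psi_1),\qquad z'(\psi_2)$$
have eigenvalues $\alpha$, $\alpha^2\gamma$, $(\alpha^2\gamma)^{-1}$ and $\alpha^{-1}$. So all lie in $B$. By maximality, the middle two lie in $P/P_0$ and so pair trivially with each other. Apply Lemma~\ref{massey} with $\psi=\psi_1+\psi_2$. It shows that $\omega(w,\cdot)$ is defined on $B$, and that $\omega(w,z'(\psi_2))=0$. Extend $\omega(w,\cdot)$ by zero on $B'$. As $\psi_2$ is arbitrary, the vector
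$$y(T')=\omega(w,b')a'-\omega(w,a')b'$$
satisfies $\bar y(T')_{\alpha^{-1}}=0$.

If the homology of $T'$ has a nonzero $\alpha^{-1}$--component in $H_1(\bar W)$, then (\ref{one}) forces $\bar y(T')_\alpha=0$. If it has none, the same conclusion follows by Galois conjugation. But the oriented cusps together are homologous to $\Sigma$, so $\sum_{T'}y(T')=\pm w$. Thus $\bar w=0$, a contradiction. This proves (\ref{two}).

Now let $p_\alpha\co H_1(T;\cc)\to V_\alpha$ be the components of the projection, and suppose $p_\alpha\ne0$. Then $p_{\alpha^{-1}}\ne0$ as well. When $p_\alpha$ and $p_\gamma$ are nonzero, $T(\alpha,\gamma)=0$ says that they have the same one-dimensional kernel. By (\ref{one}) this applies to $\alpha$ and $\alpha^{-1}$. By (\ref{two}) it applies to any other $\gamma$ and at least one of $\alpha^{\pm1}$. So all the $p_\gamma$ vanish on a common line.
\end{proof}

\section{Minimal genus and injectivity}\label{taut}

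\begin{theorem}\label{graph}
$\bar L$ is the graph of an isomorphism $\cV_0\to\cV_1$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{onto} with $R_i=\Sigma_i$. Both $Y_i$ are connected, since $S$ has as few components as possible. By duality, the image of $H^1(Y_i;D)$ in $\cV_i\oplus H^1(S;D)$ is a Lagrangian, and it maps onto $H^1(S;D)$. It is therefore the graph of a surjection $p_i\co U_i\to H^1(S;D)$, where $U_i\subset\cV_i$ and $\ker p_i=U_i^\perp$.

By the Mayer--Vietoris sequence, $U_i$ is the projection of $\bar L$ to $\cV_i$, and $\bar L$ is the preimage of the graph of an isomorphism
$$\tau\co U_0/U_0^\perp\to U_1/U_1^\perp.$$
In particular the $U_i$ are $t$--invariant and $\tau$ commutes with $t$.

Suppose $S$ has a closed component $S'$. It is nonseparating, so it is not a torus, and $H^1(S';D)\ne0$. Let $\phi'\in H^1(Y,\partial Y)$ be its dual. The computation in Lemma~\ref{closed}, carried out in $Y$, gives $\omega_{S'}(a,b)=\pm\omega_\Sigma(\delta_{\phi'}a,b)$ on $H^1(Y;D(H))$. In particular $\omega_{S'}$ depends only on restrictions to $\Sigma$.

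Comparing with (\ref{stokes}), we find $\phi\in\Phi$ such that $\omega_\Sigma(\delta_{\phi-\phi'}a,b)=0$ for all $a,b\in L\cap D(H)^{4g}$. So $\delta_{\phi-\phi'}$ preserves this Lagrangian, and hence kills the matrix of which it is the graph. By the minimality of $H$, we have $\phi|_H=\phi'$.

The derivations defined by $\Phi$ commute. They act on $\cV_i$, since they kill $I_i$. Now $\phi$ vanishes on $\pi_1Y_i$, so $\delta_\phi$ preserves $U_i$ and $U_i^\perp$ and commutes with $p_i$. Along each component of $S$, the coefficient systems of $Y_0$ and $Y_1$ are identified by a group element. The value of $\phi$ on this element is $\pm1$ for $S'$ and $0$ for the other components. After choosing the sign of $\phi$, we therefore have
$$\tau=\tau_0+\tau_1,\qquad[\delta_\phi,\tau_0]=0,\qquad[\delta_\phi,\tau_1]=\tau_1\ne0.$$

By $t$--invariance the same holds for each $t^k\phi$. Let $\Phi_0$ be the span of these classes. Then $\tau$ is a finite sum of joint eigenvectors of $\Phi_0$. Their weights form a $t$--invariant finite subset of $\Phi_0^*$, and each weight takes the value $0$ or $1$ on $\phi$. The sum of the weights is fixed by $t$, so it is zero. This contradicts $\tau_1\ne0$.

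Thus $S$ is connected. It differs from $\Sigma_0$ homologically by a sum of cusps. By Proposition~\ref{rankone}, the two surfaces define the same cup product form on $V^*$, and this form has rank $2g$. So $S$ has genus at least $g$. Then $\dim U_i/U_i^\perp\ge2g-1$, which gives $U_i=\cV_i$.
\end{proof}

\begin{corollary}\label{inject}
Each $\pi_i$ injects into $\Gamma\rtimes\langle t\rangle$.
\end{corollary}

\begin{proof}
Let $R$ be the kernel on $\pi_i'$. By Theorem~\ref{graph}, every cocycle $\pi_i'\to D$ comes from $\Gamma$, and so vanishes on $R$.

Suppose $R\ne1$. By condition (4) there is a largest $c$ such that $R$ lies in the $c$th term of the rational lower central series of $\pi_i'$. We have $c\ge2$. Let $N$ be the quotient by this term, and choose $r\in R$ outside the next term.

By Stallings' theorem~\cite{sta}, the completed group algebra of $\pi_i'$ is that of $F_i$. Some Fox derivative of $r$ has order $c-1$, and so is nonzero in the completed group algebra of $N$. That algebra is a Noetherian domain containing $\cc[N]$. Hence $r$ is nonzero in $H_1(\pi_i';D(N))$.

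Choose $m$ with $r\in\Pi_i[-m,m]$. The Fox matrix of this group has corank $2g$ over both $D(N)$ and $D(I_i)$. Adjoining the row of $r$ increases its rank over $D(N)$. Since $N$ is a quotient of $I_i$, (F2) shows that it increases the rank over $D(I_i)$ too. So some cocycle $\pi_i'\to D$ is nonzero on $r$, a contradiction.
\end{proof}

\section{Moving the Seifert surfaces}\label{moving}

From now on we regard $\pi_0'$ and $\pi_1'$ as subgroups of $\Gamma$. Let $Y(a,b)$ and $H(a,b)$ be the manifold and group associated with $\Sigma(a,b)$. Translation by $t$ identifies $Y(a,b)$ with $Y(a+1,b+1)$.

Suppose for the moment that $K_0$ is not fibered, and let $\pi_0$ act on $S^2$ by its holonomy. By Fenley's theorem~\cite{fen}, $F_0$ is quasi-Fuchsian. Let $O^-$ and $O^+$ be its two invariant discs, on the lower and upper sides of $\Sigma_0$. Put $\Pi_m=\Pi_0[0,m]$ and $\Pi=\bigcup_m\Pi_m$. The distinct discs among the $\gamma O^-$ and $\gamma t^mO^+$, for $\gamma\in\Pi_m$, are pairwise disjoint.

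\begin{lemma}\label{area}
The set $\Pi O^-$ has full measure, so the area of $\Pi_mt^mO^+$ tends to zero. There is also an $\ell$ such that any loop in $N_0[0,\ell]$ which is homotopic into both $\Sigma_0^0$ and $\Sigma_0^\ell$ is homotopic to a power of $\lambda$.
\end{lemma}

\begin{proof}
Let $h$ be the harmonic extension to ${\bf H}^3$ of the indicator function of $S^2\setminus\Pi O^-$. It is at most some $c<1$ on the half-spaces cut off by the $\Pi$--translates of the lift of $\Sigma_0$. The infinite cyclic cover of the knot complement is recurrent: cutting off linearly at level $R$, and at Euclidean height $R$ in the cusp, costs energy $O(R^{-1}\log R)$. The maximum principle on the part above $\Sigma_0$ then gives $h\le c$ everywhere. This proves the first assertion.

A closed geodesic homotopic into $\Sigma_0^k$ lies in the image of the convex core of its group, and it meets the thick part. The thick part of that core is compact. This proves the second assertion.
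\end{proof}

The next proof resembles Weyl's limit point argument for differential operators: a boundary condition imposed far away has no effect in the limit.

\begin{prop}\label{peel}
Whether or not the knots are fibered, there is an $m_0$ such that for $b-a>m_0$,
$$Y(a,b)=N_0[a,a+1]\cup Y(a+1,b)=Y(a,b-1)\cup N_1[b-1,b].$$
The unions are along $\Sigma_0^{a+1}$ and $\Sigma_1^{b-1}$, and are compatible with the inclusions of groups in $\Gamma$.
\end{prop}

\begin{proof}
By symmetry and translation it is enough to prove the first equality for $Y(0,m)$, with $m$ large. If $K_0$ is fibered it follows from Lemma~\ref{unique}, so assume not.

Give the interior of $\Sigma_0$ the conformal structure $O^-/F_0$. Give the interior of $\Sigma_1$ any punctured conformal structure, and translate it to $\Sigma_1^m$. Let $\cH_0,\cH_1$ be the reduced $L^2$--cohomology groups of their $\Gamma$--covers. These have dimension $2g-1$. As $\lambda$ has infinite order, the natural maps
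$$H^1(\Sigma_i,\partial\Sigma_i;\ell^2\Gamma)\to\cH_i\to H^1(\Sigma_i;\ell^2\Gamma)$$
are weak isomorphisms. So $\bar L$ determines a closed subspace $L_m\subset\cH_0\oplus\cH_1$.

Choose the coordinate $\zeta$ on $S^2$ with $\infty\in O^-$. Write $\zeta=\sigma+u$, with $\sigma$ supported near $\infty$ and $u$ smooth on $S^2$. Let $\alpha$ be the form equal to $du$ on the components indexed by $\Pi/F_0$, and zero on the others. We claim that
\begin{equation}\label{near}
\operatorname{dist}\big((\alpha,0),L_m\big)\to0.
\end{equation}

Let $\alpha_m$ be the part of $\alpha$ on $\Pi_mO^-$, so that $\alpha_m\to\alpha$. Fix $x\in O^-$ and $y\in O^+$. In the chordal metric, M\"obius transformations satisfy
$$|\gamma p-\gamma q|^2=|\gamma'(p)|\,|\gamma'(q)|\,|p-q|^2.$$
Also, $\sum|\gamma'(p)|^2$ over an orbit in a domain of discontinuity is bounded by a multiple of the area of the orbit of a small disc about $p$. Thus $\gamma\mapsto u(\gamma x)$ and $\gamma\mapsto u(\gamma t^my)$ are Dirichlet functions on $\Pi_m$ whose difference is square summable. They define the same class in $H^1(\Pi_m;\ell^2\Gamma)$.

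The first function shows that this class restricts to $\alpha_m$ on $F_0$. The second shows that on the standard generators of $t^mF_0t^{-m}$ it is represented by a cocycle of squared norm at most $c\cdot\operatorname{area}(\Pi_mt^mO^+)$, with $c$ independent of $m$. By Lemma~\ref{area} this tends to zero.

By Theorem~\ref{graph}, the matching class $w_m$ on $\Sigma_1^m$ is obtained by applying the $t^m$--translate of a fixed affiliated operator. So $w_m\to0$ in measure. There are therefore projections $e_m\in\cN(\Gamma)$, with traces tending to $1$, such that $\|w_me_m\|\to0$. Since $(\alpha_me_m,w_me_m)\in L_m$, this proves (\ref{near}).

The approximating classes can be represented by closed forms which are supported over compact parts of the punctured surfaces and converge to $\alpha$. Give $\Sigma(0,m)$ a conformal structure by joining the two punctures with a neck, retaining compact parts which contain these supports and exhaust the surfaces. The approximating forms then lie in the space $\cE$ for $\Sigma(0,m)$. By (\ref{dbar}), the dipoles $\Psi_m$ with principal part $\sigma$ satisfy
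$$d\Psi_m\to d\zeta\quad\text{locally uniformly on }\Pi O^-.$$

In particular each $\gamma\in\Pi$ lies in $H(0,m)$ for large $m$. Normalize $\Psi_m\to\zeta$ on $O^-$, and let $\rho_m$ be the representation of $H(0,m)$. The derivatives of $\rho_m(\gamma)^{\pm1}$ converge to those of $\gamma^{\pm1}$. Since a nontrivial $\gamma$ moves $\infty$, it follows that $\rho_m(\gamma)\to\gamma$. Hence $\Psi_m\to\zeta$ on all of $\Pi O^-$.

The convergence is geometric. Indeed, suppose $\rho_m(h_m)\to h$ along a subsequence. As $\Pi O^-$ is dense, some $z\in O^-$ has $hz\in\gamma O^-$ with $\gamma\in\Pi$. By Hurwitz's theorem and the injectivity of $\Psi_m$, the points $h_mz$ eventually lie in a fixed compact subset of that disc. So $h_m$ is eventually a fixed element of $\Pi$.

Consequently compact subsets of $({\bf H}^3\cup\Pi O^-)/\Pi$ embed in the Kleinian manifold of $H(0,m)$ for large $m$, compatibly with groups and conformal boundaries. Thus $N_0[0,1]$ embeds in $Y(0,m)$, meeting the boundary in $\Sigma_0$. Its frontier is incompressible, so its complement satisfies the hypotheses of Lemma~\ref{unique} for $\Sigma(1,m)$. The complement is therefore $Y(1,m)$.
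\end{proof}

\section{Proof of Theorem~\ref{main}}\label{end}

We will find $h\in\Gamma$ such that
\begin{equation}\label{goal}
h^{-1}\pi_1h\subset\pi_0,\qquad h^{-1}\lambda h=\lambda,\qquad h^{-1}th=\lambda^kt.
\end{equation}
This suffices. By Waldhausen's theorem, such an injection is induced by a covering map of knot exteriors. It has degree one on the boundary, so it is an orientation-preserving homeomorphism. By the theorem of Gordon and Luecke~\cite{gl}, $k=0$. The oriented knots are then isotopic.

\subsection{One of the knots is not fibered}
Say $K_0$ is not fibered. For large $m$, Proposition~\ref{peel} shows that $Y(0,m)$ contains the disjoint surfaces $\Sigma_0^j$, $1\le j\le m-m_0$. It also contains the fixed manifold $Z=Y(0,m_0+1)$, with frontier $S=\Sigma_1^{m_0+1}$. Place the curves $\partial\Sigma_0^j$ outside $Z$, and isotope so that the $\Sigma_0^j$ meet $S$ in essential curves. By Lemma~\ref{long}, such a curve is boundary parallel in $S$ if and only if it is so in $\Sigma_0^j$.

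By Lemma~\ref{area} and the normal form for amalgams, a loop homotopic into both $\Sigma_0^j$ and $\Sigma_0^{j'}$, with $|j-j'|\ge\ell$, is conjugate to a power of $\lambda$. Disjoint curves on $S$ fall into boundedly many isotopy classes. So the number of $j$ for which $\Sigma_0^j\cap S$ contains a curve that is not boundary parallel is bounded independently of $m$.

For every other $j$, the surface $S$ cuts $\Sigma_0^j$ into annuli and one piece of genus $g$. Only boundedly many of these genus $g$ pieces lie in $Z$. Otherwise, Kneser--Haken finiteness for surfaces of bounded Betti number~\cite{ff} would give two parallel ones with $|j-j'|\ge\ell$.

So for large $m$ there is a $j$ such that $\Sigma_0^j\cap Z$ consists of annuli whose boundaries are parallel to $\partial S$. Each cuts off a solid torus or a cusp neighborhood. The remainder $Z^\circ$ of $Z$ contains $\Sigma_0$, and so lies in $N_0[0,j]$.

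The manifold $Z$ contains $N_1[m_0,m_0+1]$. By Lemma~\ref{long}, the annuli can be made to meet it in annuli whose boundaries are parallel to the longitude. These are boundary parallel, because $K_1$ is hyperbolic. Hence a deformation retract of $N_1[m_0,m_0+1]$ lies in $Z^\circ$, with its longitude homotopic there to $\lambda$. This gives $h\in H(0,m)$, commuting with $\lambda$, such that
$$h^{-1}\,\Pi_1[m_0,m_0+1]\,h\subset\pi_0'.$$

Let $F=\theta^{m_0}(F_1)$ and $p=h^{-1}\theta(h)$. Then $p$ conjugates $\theta(h^{-1}Fh)$ to $h^{-1}\theta(F)h$. Both groups lie in $\Pi_0[-n,n]$ for some $n$. For large $n'$ we have $p\in H(-n',n')$, and this group splits along $\Sigma_0^n$ and $\Sigma_0^{n+\ell}$.

Suppose $p\notin\Pi_0[-n',n+\ell]$. Then $h^{-1}\theta(F)h$ fixes a path in the Bass--Serre tree which crosses $N_0[n,n+\ell]$. By Lemma~\ref{area}, each of its elements is conjugate to a power of $\lambda$. This is impossible, since $F_1$ has nonzero image in $H_1(\Gamma;\qq)$.

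So $p\in\pi_0'$. As $p$ commutes with $\lambda$, it equals some $\lambda^k$, and $h^{-1}th=\lambda^kt$. The group $\pi_1$ is generated by $t$ and $\Pi_1[m_0,m_0+1]$, so (\ref{goal}) holds.

\subsection{Both knots are fibered}
By Lemma~\ref{unique}, the product structures identify $Y(1,1)$ with $Y(0,0)=Y$. So $\theta(H)=H$, and the two pseudo-Anosov monodromies extend to a homeomorphism of $Y$. The surfaces $\Sigma_i$ are incompressible in $Y$ by Corollary~\ref{inject}.

By Johannson's finiteness theorem~\cite[Corollary 27.6]{joh}, some power of this homeomorphism is isotopic to one supported in the characteristic submanifold of $(Y,\Sigma_0\cup\Sigma_1)$. A pseudo-Anosov map has no periodic essential proper subsurface. So all of $\Sigma_0$ is horizontal boundary of an $I$--bundle. This bundle is a product, since $\chi(\Sigma_0)$ is odd, and its other end is $\Sigma_1$.

The rest of $Y$ is a solid torus or a cusp neighborhood, attached along a longitudinal annulus. Hence $F_0$ is its own normalizer in $H$, and $h^{-1}F_1h=F_0$ for some $h\in H$ commuting with $\lambda$. The element $h^{-1}\theta(h)$ normalizes $F_0$ and commutes with $\lambda$, so it is a power of $\lambda$. Again (\ref{goal}) holds, and the proof is complete. \qed

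\section{Examples: reversal and mutation}\label{examples}

Condition (4) is known for fibered knots, for two-bridge knots~\cite{john}, and for pseudo-alternating knots whose Alexander polynomial has prime power leading coefficient~\cite{mm}; see~\cite{john} for this formulation. The following criterion makes no reference to a diagram or a fibration.

\begin{prop}\label{crit}
Let $K$ be hyperbolic, with group $\pi$. Suppose the component of $\operatorname{Hom}(\pi,SL_2(\cc))$ containing a lift of the holonomy also contains a reducible representation. Then $\pi'$ is residually torsion-free nilpotent.
\end{prop}

\begin{proof}
Let $(\mathcal O,\mathfrak m)$ be the local ring of the component at an upper triangular representation. The tautological representation $\pi\to SL_2(\mathcal O)$ is faithful. Modulo $\mathfrak m$, the image of $\pi'$ is unipotent upper triangular. So modulo $\mathfrak m^k$ it lies in a unipotent complex algebraic group, which is torsion-free and nilpotent. Finally, $\bigcap\mathfrak m^k=0$.
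\end{proof}

A simple root of $\Delta_K$ gives a reducible representation which is a limit of irreducible ones~\cite{hps}. Combining this with Proposition~\ref{crit} gives the following.

\begin{corollary}
Consider the hyperbolic knots whose Alexander polynomial is irreducible, not cyclotomic, and of degree twice the genus, and whose $SL_2(\cc)$ character variety has only one component containing irreducible characters. No two distinct such knots are topologically concordant. \qed
\end{corollary}

The class $\cG$ is closed under reversal and reflection, and it contains no slice knots. Theorem~\ref{main} therefore settles, for all its members at once, the questions about reversal and mutation studied in~\cite{kl,hkl}.

\begin{corollary}
Let $K\in\cG$. In both the smooth and the topological concordance groups:
\begin{enumerate}
\item $K$ is concordant to its reverse if and only if it is reversible;
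\item $K$ has order two if and only if it is negative amphichiral;
\item a mutant of $K$ which lies in $\cG$ is concordant to $K$ if and only if it is isotopic to $K$. \qed
\end{enumerate}
\end{corollary}

For example, $8_{17}$ is hyperbolic, fibered and nonreversible. Its Alexander polynomial $t^6-4t^5+8t^4-11t^3+8t^2-4t+1$ is irreducible and not cyclotomic. So the theorem of Kirk and Livingston that it is not concordant to its reverse follows without computing a twisted polynomial.

\end{document}
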